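\documentclass[preprintnumbers,amsmath,amssymb,prl]{revtex4}

\begin{document}
\title{Temperature bounds the relaxation time of Kerr black holes from both sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a fixed co-rotating multipole, a nearly extremal Kerr black hole has
quasinormal modes whose damping rates are of the order of its temperature $T$.
We prove that no mode is parametrically slower. There is an absolute constant
$c>0$ such that $|\Im\omega|\geq cT$ for every scalar, electromagnetic and
gravitational mode of every subextremal Kerr black hole. The bound is
{\it uniform} in the spin of the hole, the multipole numbers and the overtone.
We prove with the same uniformity that long-lived modes must rotate in step with
the horizon. We also show rigorously that modes with $|\Im\omega|<\pi T$ exist at
every spin. The relaxation time defined by the whole spectrum therefore obeys
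$1/\pi T<\tau\leq 1/cT$.
\end{abstract}
\maketitle

A disturbed black hole returns to equilibrium by shedding radiation to infinity
and through its horizon. Over a long intermediate stage this radiation is a sum
of damped oscillations $e^{-i\omega t}$, the quasinormal modes (QNMs)
\cite{Review}. We write $\omega=\omega_R-i\omega_I$. The ringing lasts as long as
its least damped component, so the natural relaxation time of a field is
$\tau=1/\inf\omega_I$. The infimum runs over {\it all} its multipoles and
overtones.

Rotation slows the ringdown. When the specific angular momentum $a$ approaches
the mass $M$, the temperature $T$ tends to zero and a family of modes moves
towards the real axis. These modes suggest that $\tau\sim1/T$. However, they are
computed one multipole at a time, and there are infinitely many multipoles.
Moreover, in the extremal limit trapped light rays reach both the horizon and the
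threshold of superradiant amplification. A mode whose multipole number grows as
the hole cools could then conceivably live much longer than $1/T$. The main
purpose of this paper is to exclude this.

The earlier results that bear on the question are the following.

\begin{itemize}
\item Starting from Detweiler's matched expansion \cite{Det}, Hod \cite{Hod08}
obtained $\omega\simeq m\Omega-2\pi iT(n+\frac12)$ for co-rotating equatorial
modes. Here $m$ is the azimuthal number and $\Omega$ is the angular velocity of
the horizon. He concluded that his relaxation bound $\tau\geq1/\pi T$
\cite{Hod07} is saturated as $T\to0$. Gruzinov \cite{Gruz} found that
$\omega_I/\pi T$ in fact keeps oscillating slightly about $1$ for $n=0$. These
``zero-damped'' modes have since been analyzed in much more detail
\cite{Yang,Later}. The expansions do not cover all multipoles and frequencies
uniformly, so they give no upper bound on $\tau$. Rigorous results on
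zero-damped modes are available for spherically symmetric backgrounds \cite{Joy}.

\item At fixed spin and large $m$, geometrical optics relates the damping rate to
the instability of the circular photon orbit \cite{Mash}. Hod \cite{Hod22} used
this formula to verify the relaxation bound near extremality. Rigorous
high-frequency expansions are known for spherical holes and for slowly rotating
Kerr--de Sitter holes \cite{SZD}.

\item There are no modes with $\omega_I\leq0$ and $\omega\neq0$
\cite{Whit,Real,TdC}. The quantitative form in \cite{TdC} is uniform in $a$, but
it concerns compact sets of real frequencies that avoid $0$ and $m\Omega$. For the
scalar field, QNMs were constructed rigorously in \cite{Stu,GW}. Stucker
\cite{Stu} showed that they stay away from the real axis at high and at low
frequency. This makes $\tau$ finite for each $a<M$, with no control as $a\to M$.
\end{itemize}

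We use units $G=c_{\rm light}=\hbar=M=1$. We consider all $0\leq a<1$ and fields
of spin weight $s\in\{0,\pm1,\pm2\}$. Our main result is that there is an
absolute constant $c>0$ such that every QNM obeys
\begin{equation}\label{A}
\omega_I\geq cT .
\end{equation}
The second result concerns the real part. For each $\delta>0$ there is a
$c_\delta>0$, depending on $\delta$ alone, such that every QNM obeys
\begin{equation}\label{B}
\omega_I<c_\delta\quad\Longrightarrow\quad|\omega-m\Omega|<\delta\,(1+|m|).
\end{equation}
The third shows that (\ref{A}) is optimal up to the constant. Let $r_0\in(1,3]$
be the radius of the co-rotating photon orbit, so that $2a=\sqrt{r_0}(3-r_0)$.
For each $a$ and $s$ there are QNMs with
\begin{equation}\label{C}
\omega=\frac{m}{r_0^{3/2}+a}+(1-i)\gamma_0+o(1)\quad(m\to\infty),\qquad
\gamma_0\equiv\frac{\sqrt3\,(r_0-1)}{2r_0(r_0+3)}<\pi T .
\end{equation}
To our knowledge (\ref{A}) and (\ref{B}) are new. The value $\gamma_0$ is that of
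geometrical optics \cite{Mash}, and what we add in (\ref{C}) is a proof at every
spin. The method combines Whiting's transformation \cite{Whit} with a complex
deformation of the radial coordinate \cite{Dist}. The deformation has the
arctangent profile familiar from Morawetz estimates \cite{BS}. The key step is to
center this profile so that the estimate survives the limit $T\to0$.

Put $\epsilon=(1-a^2)^{1/2}$ and $r_+=1+\epsilon$. Then $T=\epsilon/4\pi r_+$ and
$\Omega=a/2r_+$. Let $u$ be the cosine of the polar angle. The angular and radial
Teukolsky equations \cite{Teu} are
\begin{equation}\label{ang}
-[(1-u^2)S']'+\Big[\frac{(m+su)^2}{1-u^2}-2am\omega+2a\omega su
+a^2\omega^2(1-u^2)\Big]S=\lambda S ,
\end{equation}
\begin{equation}\label{rad}
\Delta^{-s}(\Delta^{s+1}R')'+\Big[\frac{K^2-2is(r-1)K}{\Delta}
+4is\omega r-\lambda+s\Big]R=0 ,
\end{equation}
with $\Delta=r^2-2r+a^2$ and $K=(r^2+a^2)\omega-am$. Here $\lambda$ may be any
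eigenvalue for which $S$ is regular at $u=\pm1$. It is related to the separation
constant $A$ of \cite{Hod08} by $\lambda=A+s+a^2\omega^2-2am\omega$. In terms of
$y=(r-r_+)/2\epsilon$ and ${\cal R}=\Delta^{s/2}R$, Eq. (\ref{rad}) reads
\begin{equation}\label{heun}
[y(1+y){\cal R}']'=\Big[\frac{(\mu_1+\mu_2)^2}{4y}-\frac{(\mu_1-\mu_2)^2}{4(1+y)}
+\frac{\Lambda^2}{4}y(1+y)+\Lambda\mu_3\big(y+\tfrac12\big)-E\Big]{\cal R},
\end{equation}
where, with $b\equiv2\omega-am$,
\begin{equation}
\mu_1=-s-2i\omega,\quad \mu_2=-ib/\epsilon,\quad \mu_3=s-2i\omega,\quad
\Lambda=-4i\omega\epsilon,\quad E=4\omega^2+2\omega b-s^2-\lambda .
\end{equation}

By mode stability and the symmetry $(\omega,m)\to(-\bar\omega,-m)$, we may take
$\omega=|\omega|e^{-i\alpha}$ with $0<\alpha\leq\pi/2$. A {\it mode} of
(\ref{heun}) is a nonzero solution with two properties. It is ingoing: it equals
$y^{(\mu_1+\mu_2)/2}$ times a function holomorphic at $y=0$. It is outgoing: it
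behaves as $e^{-\Lambda y/2}y^{-1-\mu_3}$ along the rays $\alpha<\arg y<\pi$. On
these rays the outgoing solution decays exponentially and every independent
solution grows. These are the usual QNM conditions, continued analytically from
the upper half plane.

We need three elementary facts about $\lambda$. Normalize $\int|S|^2du=1$, write
$\langle\cdot\rangle$ for averages with weight $|S|^2$, and let
$L^2=\int(1-u^2)|S'|^2du+\langle(m+su)^2/(1-u^2)\rangle$. Then $|m|\leq L+2$, and
\begin{equation}\label{lam}
\lambda=L^2-2am\omega+2a\omega s\langle u\rangle+a^2\omega^2\langle1-u^2\rangle .
\end{equation}
It follows that
\begin{equation}\label{lam2}
|\Im\lambda|\lesssim\omega_I(1+|\omega|+|b|),\qquad
m^2\lesssim1+|\lambda|+|\omega|^2,\qquad
\Re\lambda\geq(m-2-\omega_R)_+^2-8\omega_R-\omega_I^2 .
\end{equation}
For the last inequality, note that the real part of the potential in (\ref{ang})
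equals $[m+su-a\omega_R(1-u^2)]^2/(1-u^2)+4a\omega_Rsu-a^2\omega_I^2(1-u^2)$.

Superradiance spoils the sign of the horizon flux in (\ref{heun}). It is removed
by {\it Whiting's transformation}, which exchanges $\mu_2$ and $\mu_3$
\cite{Whit,Hidden}. We need it below the real axis, so we prove the following
version: if $\mu_1+\mu_2\notin\mathbb Z$ and (\ref{heun}) has a mode, then so
does the equation with $\mu_2\leftrightarrow\mu_3$.

Substitution shows that
$G=e^{-\Lambda y/2}y^{(\mu_1+\mu_2)/2}(1+y)^{(\mu_1-\mu_2)/2}{\cal R}$ is
annihilated by the formal transpose of
\begin{eqnarray}
{\cal L}_y&=&y(1+y)\partial_y^2+[1+\mu_1+\mu_2+2(1+\mu_1)y-\Lambda y(1+y)]\partial_y
\nonumber\\
&&-\Lambda(1+\mu_1+\mu_3)y+E+\mu_1(\mu_1+1)-\tfrac12\Lambda(1+\mu_1+\mu_2+\mu_3).
\end{eqnarray}
Let $\tilde{\cal L}$ be this operator with $\mu_2\leftrightarrow\mu_3$. One checks
that ${\cal L}_ye^{-\Lambda Yy}=\tilde{\cal L}_Ye^{-\Lambda Yy}$. Define
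$H(Y)=\int e^{-\Lambda Yy}G(y)\,dy$. The contour comes in from infinity along the
ray $\arg(\Lambda y)=-\beta$, with $0<\beta<\pi/2$, circles $y=0$, and returns
along the same ray. The integral converges for $\Re[e^{-i\beta}(1+Y)]>0$. By
varying $\beta$ we see that $H$ is holomorphic at $Y=0$ and for
$0\leq\arg Y<\pi$.

Integration by parts gives $\tilde{\cal L}H=0$. Equivalently,
$\psi=e^{-\Lambda Y/2}Y^{(\mu_1+\mu_3)/2}(1+Y)^{(\mu_1-\mu_3)/2}H$ solves the
exchanged equation. Near zero, $G$ is $y^{\mu_1+\mu_2}$ times a holomorphic
function. Take $\beta=\frac12\arg Y$ and let $|Y|\to\infty$. Watson's lemma for
loop integrals \cite{Olver} gives $H\sim C\,Y^{-1-\mu_1-\mu_2}$, and $C\neq0$
because $\mu_1+\mu_2\notin\mathbb Z$. Hence $\psi$ is a mode, as claimed.

In our case $\mu_1+\mu_2=-s-i(\omega-m\Omega)/2\pi T$. The transformation
therefore applies if $\omega_I<2\pi T$ or if $\omega_R\neq m\Omega$. Since
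$\mu_1+\mu_3=-4i\omega$, it applies in the opposite direction if $\omega_R>0$. We
rename $Y$ as $y$ and put $v=y/(1+y)$. The transformed equation is
\begin{equation}\label{psi}
[y(1+y)\psi']'=U\psi,\qquad
U=\lambda+s^2v-4(1+y)\big(\omega^2/y+\omega b+\omega^2\epsilon^2y\big),
\end{equation}
with $\psi\sim y^{-2i\omega}$ at $y=0$. For $\phi=(1+y)^{1/2}\psi$ and $z=\ln y$
it becomes
\begin{equation}\label{phi}
\phi_{zz}+q\phi=0,\qquad
q=4\omega^2+4\omega by+4\omega^2\epsilon^2y^2-(\lambda+\tfrac12)v-(s^2-\tfrac14)v^2 .
\end{equation}

We shall prove that there is {\it no sequence} of modes of (\ref{psi}) with
$\omega_I\to0$ that satisfies either of the hypotheses
\begin{equation}\label{H}
{\rm (H1)}\quad g\equiv\omega_I/\epsilon\to0,\qquad\qquad
{\rm (H2)}\quad |b|\gtrsim1+|\omega| .
\end{equation}
All of $a$, $m$ and $\lambda$ may vary along the sequence. We pass to
subsequences freely. The constants implied by $\lesssim$, $\gtrsim$, $\asymp$ and
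$O(\cdot)$ are the same for all terms of the sequence.

This statement implies (\ref{A}) and (\ref{B}). Indeed $T\asymp\epsilon$, so a
failure of (\ref{A}) produces a sequence with (H1). A failure of (\ref{B})
produces a sequence with $\omega_I\to0$ and $|\omega-m\Omega|\gtrsim1+|m|$. Then
$\epsilon\to0$ by (\ref{A}). Since $b=2(\omega-m\Omega)-2\epsilon m\Omega$ and
$2|\omega|\leq|b|+|m|$, this sequence satisfies (H2).

We first dispose of {\it low frequencies}, $\omega\to0$. Take the ray
$y=\rho e^{i\varphi}$ with $\varphi=\alpha+\pi/8$. Multiply (\ref{psi}) by
$\bar\psi$ and integrate from a point $\rho_1>0$. With $w_1$ the value of
$y\psi_y/\psi$ at that point, we get
\begin{equation}\label{low}
(\rho_1+e^{-i\varphi})w_1|\psi(\rho_1)|^2+\int_{\rho_1}^\infty
\big[\rho(\rho+e^{-i\varphi})|\psi_\rho|^2+U|\psi|^2\big]d\rho=0 .
\end{equation}
We apply to this the real-linear functional
${\cal P}(Z)=-\Im(e^{-i\vartheta}Z)/\sin\vartheta$, where $\vartheta=\pi/8+o(1)$.
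It has ${\cal P}(1)=1$ and ${\cal P}(e^{-i\varphi})>0$.

The part of $U$ that grows with $\rho$ is
$-4|\omega|(b+\omega\epsilon^2)e^{i\pi/8}\rho-4|\omega|^2\epsilon^2e^{i\pi/4}\rho^2$.
Under (H1) take $\vartheta=\pi/8$. Then ${\cal P}$ of this part is at least
$4(|\omega|\epsilon\rho)^2-Cg|\omega|\epsilon\rho\geq-C^2g^2$. Under (H2) the
phase of $b+\omega\epsilon^2$ is $o(1)$ modulo $\pi$. We then choose $\vartheta$
so that ${\cal P}$ annihilates the linear term, and the quadratic term
contributes positively. In both cases, using (\ref{lam}),
\begin{equation}
{\cal P}(U)\geq{\cal P}(\lambda+s^2v)-C|\omega|^2/\rho-o(L+1),\qquad
\lambda=L^2+o(L+1).
\end{equation}

If $L\to\infty$, put $\rho_1=\eta/L^2$ with a small fixed $\eta$. Then
${\cal P}(U)\geq L^2/2$ for $\rho\geq\rho_1$. As a function of $L^2y$, the
normalized Frobenius solution tends to the Bessel function $I_0(2L\sqrt y)$.
Hence $(\rho_1+e^{-i\varphi})w_1\to\eta+O(\eta^2)$. All terms in (\ref{low}) then
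have positive ${\cal P}$, which is impossible.

If $L$ is bounded, we may take $m$ constant. The operator in (\ref{ang}) differs
by $o(1)$ in norm from its self-adjoint value at $\omega=0$. Thus
$\lambda\to l(l+1)-s^2$ for an integer $l\geq|s|$. The Frobenius solution tends to
$(1+y)^{|s|}\,{}_2F_1(|s|-l,|s|+l+1;1;-y)$, a polynomial of degree $l$. For large
fixed $\rho_1$ we therefore have $w_1=l+O(1/\rho_1)+o(1)$. Expanding
$\int|\rho\psi_\rho+\psi/2|^2\geq0$ gives
$\int\rho^2|\psi_\rho|^2\geq\frac14\int|\psi|^2+\frac12\rho_1|\psi(\rho_1)|^2$.
So ${\cal P}$ of the left side of (\ref{low}) is at least
\begin{equation}
\big[(l+\tfrac12)\rho_1-O(1)\big]|\psi(\rho_1)|^2+
\big[(l+\tfrac12)^2-O(1/\rho_1)-o(1)\big]\int_{\rho_1}^\infty|\psi|^2d\rho>0 ,
\end{equation}
which is again impossible.

From now on $|\omega|\gtrsim1$, so that $\alpha\asymp\omega_I/|\omega|\to0$. Put
$N=|\lambda|+|\omega|^2$. By (\ref{lam2}), $|b|\lesssim\sqrt N$,
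$\Im\lambda=o(\sqrt N)$ and $\Re\lambda\geq-O(|\omega|)$. We may therefore assume
that one of four cases holds:
\begin{itemize}
\item[(i)] $N$ is bounded;
\item[(ii)] $|\omega|\to\infty$ and $\lambda/|\omega|^2\to0$;
\item[(iii)] $|\omega|\to\infty$ and $\lambda/|\omega|^2$ has a finite positive limit;
\item[(iv)] $\Re\lambda/|\omega|^2\to+\infty$.
\end{itemize}
We write $x=\Re z$ and $\rho=|y|=e^x$. Primes now denote $d/dx$.

The {\it horizon condition} can be moved to the radius
$\rho_L=e^{x_L}=\eta|\omega|^2/N$, where $\eta$ is small and fixed. For a Taylor
series $F=\sum F_ny^n$ put $\|F\|=\sum|F_n|\rho_L^n$. Then
$\|q-4\omega^2\|\lesssim N\rho_L$, so $\|q-4\omega^2\|\leq\omega_R^2$ for small
$\eta$. Write $w\equiv\phi_z/\phi=-2i\omega+F$ with $F_0=0$. The Riccati equation
$w_z+w^2+q=0$ becomes
\begin{equation}
F_n=-(n-4i\omega)^{-1}(q-4\omega^2+F^2)_n\qquad(n\geq1).
\end{equation}
Since $|n-4i\omega|\geq4\omega_R$, the right side is a contraction of the ball
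$\|F\|\leq\omega_R/2$. Its fixed point gives the Frobenius solution. Therefore
\begin{equation}\label{robin}
|w+2i\omega|\leq\omega_R/2\qquad\mbox{for }|y|\leq\rho_L .
\end{equation}
Note that $\rho_L\asymp1$ in cases (i)--(iii).

Next we describe the {\it shape of the potential}. Write $q=V+V_*+q_1$, where
$V+V_*$ is obtained from (\ref{phi}) by replacing each coefficient with its real
part. In cases (ii)--(iv) we take $V_*=0$ and
\begin{equation}\label{V}
V=4\Re(\omega^2)+By+p^2y^2-Dv-(s^2-\tfrac14)v^2 .
\end{equation}
Here $B=4\omega_R\Re b-8\omega_I^2$, $p^2=4\epsilon^2\Re(\omega^2)$ and
$D=\Re\lambda+\frac12$. In case (i) we move the last two terms of (\ref{V}) into
$V_*$ and set $D=0$. We have $p\asymp\epsilon|\omega|$ and
$|B|\lesssim|\omega|\sqrt N$. The size of the derivatives of $V$ is measured by
\begin{equation}
W(x)^2=\frac{|D|\rho}{(1+\rho)^2}+|B|\rho+p^2\rho^2 ,
\end{equation}
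which obeys $|W'|\leq W$. Let $x_0=\ln\rho_0$ minimize $V$ on the real half line
$x\geq x_L$. Put $W_0=W(x_0)$ and $\sigma(x)=\min(1,|x-x_0|)$. We claim that
$\rho_0\gtrsim1$ and that, for $x\geq x_L$ and $|\Im z|\leq1$,
\begin{equation}\label{shape}
|V_z|+|V_{zz}|\lesssim W^2,\qquad {\rm sgn}(x-x_0)\,V'(x)\gtrsim\sigma W^2 .
\end{equation}

In case (ii), the last inequality of (\ref{lam2}) gives
$m\leq(1+o(1))\omega_R$. Hence $B\gtrsim|\omega|^2\gg|D|+1$, so $x_0=x_L$ and
$V'\asymp W^2$. The first bound of (\ref{shape}) is now immediate in all four
cases, and the second is proved in case (ii).

In the other cases $D=0$ or $D\to+\infty$, so $V$ is {\it convex} in $y>0$, with
$\partial_y^2V\asymp D(1+y)^{-3}+p^2$. Integrating from $\rho_0$ to any
$\rho\gtrsim1$ gives $|V'|\gtrsim\sigma[D\rho/(1+\rho)^2+p^2\rho^2]$, with the
stated sign. Also $|B|\rho\lesssim|V'|+D\rho/(1+\rho)^2+p^2\rho^2$. This proves
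(\ref{shape}) for $\rho\gtrsim1$. Smaller $\rho$ occur only in case (iv). There
$|B|+p^2=o(D)$, so $\rho_0\to\infty$, and
\begin{equation}\label{inner}
-V'\asymp D\rho\asymp W^2\gtrsim|\omega|^2\qquad(\rho_L\leq\rho\leq1).
\end{equation}
This completes the claim.

If $x_0>x_L$, then $V'(x_0)=0$. It follows that
\begin{equation}\label{crit}
p^2\rho_0\lesssim|B|+\frac{D}{(1+\rho_0)^2},\qquad\mbox{and hence}\qquad
\frac{W^2}{\rho}\gtrsim\frac{W_0^2}{\rho_0}\geq pW_0\quad\mbox{for }x\leq x_0 .
\end{equation}

The remainder $q_1$ contains the effect of the damping. From (\ref{lam2}) and
$|b|\lesssim1+|B|/|\omega|$ we get, for $|\Im z|\leq1$,
\begin{equation}\label{q1}
|q_1|\lesssim\omega_I|\omega|(1+\rho)+\alpha(|B|\rho+p^2\rho^2).
\end{equation}
Under (H1), $\omega_I|\omega|\asymp gp$ and $\alpha\lesssim g\epsilon$. In cases
(i)--(iii) we also have $|B|+|D|\lesssim|\omega|^2$. So $\alpha|B|\lesssim gp$,
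and $\rho_0\lesssim\epsilon^{-2}$ by (\ref{crit}). The latter gives
$\alpha p^2\rho^2\asymp gp\epsilon^2\rho^2\lesssim gp\rho$ for $x\leq x_0+1$.
Under (H2), $|B|\gtrsim|\omega|^2$. Using (\ref{inner}) for small $\rho$, we
conclude that
\begin{equation}\label{gain}
|q_1|\lesssim
\begin{cases}
g\,(p\rho+\epsilon\sigma^2W^2)&\text{under (H1), cases (i)--(iii)},\\
g\,(p\rho+\epsilon W^2)&\text{under (H1), case (iv)},\\
\alpha W^2&\text{under (H2)}.
\end{cases}
\end{equation}

We now choose the {\it complex contour}. Near extremality $V$ can be almost flat
on an arbitrarily long interval around $x_0$. We therefore center the deformation
at the outer end of that interval. Let $x_1$ be the smallest number
$\geq x_0+3$ such that $V'\geq40$ on $[x_1-2,\infty)$. Put
\begin{equation}
h(x)=\frac{1}{1+(x-x_1)^2},\qquad f(x)=\int_{x_0}^xh,\qquad z(x)=x+i\theta f(x),
\end{equation}
where $\theta>0$ is a small constant. In case (i) we add to $h$ a second term
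$1/[1+(x-x_L)^2]$. In all cases $|h'|\leq2h^{3/2}$ and
$h(x_0)\sigma\lesssim|f|\lesssim\sigma$. Moreover $fV'\geq0$ everywhere. For
$x\geq x_1-2$ we have $f\geq\frac1{10}$ and $fV'\geq4$.

We regard $\phi$ as a function of $x$ along the contour. At infinity $\arg y$
tends to a value of at least $\theta\pi/2$, which eventually exceeds $\alpha$. So
$\phi$ decays exponentially in $\rho$, and
\begin{equation}
{\cal N}=\int_{x_L}^\infty\big[h|\phi'|^2+(h^2+fV')|\phi|^2\big]dx
\end{equation}
is finite and positive. Here and below $V'$ is evaluated at the real point $x$.
Multiply $z'^{-1}(\phi'/z')'+q\phi=0$ by $\bar\phi$ and integrate by parts:
\begin{equation}\label{id}
-\frac{w}{z'}|\phi|^2\Big|_{x_L}+\int_{x_L}^\infty\Big[-\frac{|\phi'|^2}{z'^2}
+\frac{z''}{z'^3}\bar\phi\phi'+q|\phi|^2\Big]dx=0 .
\end{equation}
We take the imaginary part. By (\ref{robin}), the boundary term contributes at
least $\omega_R|\phi(x_L)|^2$ when $\theta$ is small. By (\ref{shape}),
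$\Im V(z)=\theta fV'+O(\theta^2f^2W^2)$ and $f^2W^2\lesssim fV'$. Hence
\begin{equation}\label{im}
\omega_R|\phi(x_L)|^2+\theta\int\big[2h|\phi'|^2+h'\Re(\bar\phi\phi')+fV'|\phi|^2\big]dx
\leq O(\theta^2){\cal N}+\int\big(|\Im V_*|+|q_1|\big)|\phi|^2dx .
\end{equation}

For a single term $h=1/(1+X^2)$, with $X=x-x_1$ or $X=x-x_L$, one has
\begin{equation}\label{hardy}
2h|\phi'|^2+h'\Re(\bar\phi\phi')+\tfrac12(h'|\phi|^2)'
\geq\tfrac25h|\phi'|^2+\big(\tfrac12X^2-1\big)h^3|\phi|^2 .
\end{equation}
This follows from $h''=(6X^2-2)h^3$ and
$2|h'\phi\phi'|\leq\frac85h|\phi'|^2+\frac52X^2h^3|\phi|^2$. The last coefficient
in (\ref{hardy}) is at least $h^2/5$ for $|X|\geq2$, and at least $h^2/5-2$ for
$|X|\leq2$. Near $x_1$ the deficit $-2$ is covered by $\frac12fV'$. So the
integral on the left of (\ref{im}) is at least ${\cal N}/10-|\phi(x_L)|^2$ in
cases (ii)--(iv).

Case (i) has two extra terms: the deficit on $[x_L,x_L+2]$, and
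$|\Im V_*|\lesssim\theta e^{-x}$. For $x\geq x_L+C$, with $C\geq2$ large and
independent of $\theta$, the latter is below $\theta h^2/40$. On $[x_L,x_L+C]$
the coefficient $q$ is bounded, and so is the initial value of $w$. Gronwall's
inequality gives $|\phi|\lesssim|\phi(x_L)|$ there. The extra terms therefore cost
at most $\theta{\cal N}/40+O(\theta)|\phi(x_L)|^2$.

Since $\omega_R\gtrsim1$, we can now fix $\theta$ so small that, in every case,
\begin{equation}\label{main}
{\cal N}\lesssim\int_{x_L}^\infty|q_1||\phi|^2dx .
\end{equation}

It remains to show that the right side of (\ref{main}) is $o({\cal N})$. We use
three {\it lower bounds} on ${\cal N}$. The first follows at once from
(\ref{shape}):
\begin{equation}\label{N1}
{\cal N}\gtrsim h(x_0)\int\sigma^2W^2|\phi|^2dx .
\end{equation}
The second is the uncertainty principle on
$I=[x_0-1,x_0+1]\cap[x_L,\infty)$. If $h(x_0)\gtrsim1$, then
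\begin{equation}\label{N2}
{\cal N}\gtrsim\int_I\big[|\phi'|^2+(1+W_0^2\sigma^2)|\phi|^2\big]dx
\gtrsim W_0\int_I|\phi|^2dx .
\end{equation}
For bounded $W_0$ the last step is trivial. For large $W_0$ it follows from
Poincar\'e's inequality on $\sigma\leq2W_0^{-1/2}$.

The third bound is that the factor $\sigma^2$ may be {\it dropped} from
(\ref{N1}) in case (iv), and also whenever $W_0/|\omega|\to\infty$. In both
situations $\rho_0\to\infty$, because $W(x_L)\lesssim|\omega|$ in cases
(i)--(iii). So $V'(x_0)=0$, which gives $B\rho_0=-2p^2\rho_0^2+O(D/\rho_0)$.
Consequently
\begin{equation}
V(x_0)=-p^2\rho_0^2-(1+o(1))D+O(|\omega|^2),\qquad
W_0^2\lesssim p^2\rho_0^2+D/\rho_0 .
\end{equation}
In both situations $p^2\rho_0^2+D\gg|\omega|^2$. Thus $V(x_0)\to-\infty$ and
$|V(x_0)|\gtrsim W_0^2$. By (\ref{gain}), $q_1=o(1+W_0^2)$ on $I$. Hence there is
a small fixed $\sigma_0$ such that $\Re(z'q)\leq-1$ for $\sigma\leq2\sigma_0$.
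Let $\chi$ be a cutoff that equals $1$ for $\sigma\leq\sigma_0$ and $0$ for
$\sigma\geq2\sigma_0$. Multiply $(\phi'/z')'+z'q\phi=0$ by $\chi^2\bar\phi$,
integrate, and take the real part. The Cauchy--Schwarz inequality gives
$\int\chi^2|\phi|^2\lesssim\int\chi'^2|\phi|^2$. Since $\sigma\geq\sigma_0$ on
the support of $\chi'$, the third bound follows.

Assume (H1). We claim that
\begin{equation}\label{key}
h(x_0)\gtrsim\epsilon,\qquad\int p\rho\,|\phi|^2dx\lesssim{\cal N}.
\end{equation}
For $x\geq x_1-2$ we have $W^2\gtrsim V'\geq40$, so
$p\rho\leq W\lesssim W^2\lesssim fV'$. For smaller $x$ there are two
possibilities.

If $x_1>x_0+3$, then $V'(x_1-2)=40$, and (\ref{shape}) gives $pe^{x_1}\lesssim1$.
Thus $p\rho\lesssim e^{x-x_1}\lesssim h^2$ for all $x\leq x_1$. At $x=x_0$ this
also gives $\epsilon\lesssim p\rho_0\lesssim h(x_0)$.

If $x_1=x_0+3$, then $h(x_0)\geq\frac1{10}$ and $W_0\asymp W(x_0+1)\gtrsim1$. On
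$I$ we use $p\rho\lesssim W_0$ and (\ref{N2}). For $x\leq x_0-1$, Eq.
(\ref{crit}) gives $p\rho\lesssim W^2\lesssim fV'$.

This proves (\ref{key}). Now combine (\ref{gain}), (\ref{N1}) and (\ref{key}),
using the third bound in case (iv). The right side of (\ref{main}) is
$O(g){\cal N}$, and $g\to0$. This contradiction proves (\ref{A}).

Assume instead (H2). Then $W^2\geq|B|\rho\gtrsim e^{x-x_0}$, so $x_1-x_0$ is
bounded and $h(x_0)\gtrsim1$. If $W_0\lesssim|\omega|$, then (\ref{gain}),
(\ref{N1}) and (\ref{N2}) bound the right side of (\ref{main}) by
$O(\alpha+\alpha W_0){\cal N}=O(\omega_I){\cal N}$. If $W_0/|\omega|\to\infty$,
the third bound gives $O(\alpha){\cal N}$. Either way we have a contradiction,
and (\ref{B}) is proved.

We turn to the {\it existence} of the modes (\ref{C}). Fix $a$ and $s$. Put
$\omega_0=m/(r_0^{3/2}+a)$ and $\omega=\omega_0+\zeta$, with $\zeta$ in a small
closed disc about $(1-i)\gamma_0$, and let $m\to\infty$. The definition of $r_0$
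gives
\begin{equation}\label{orbit}
4\epsilon^2=(r_0-1)^2(4-r_0),\qquad 4am=r_0(9-r_0^2)\omega_0,\qquad
m^2-a^2\omega_0^2=3r_0^2\omega_0^2 .
\end{equation}

After subtraction of $(m-a\omega)^2$, the potential in (\ref{ang}) is
$(m^2u^2+2msu+s^2u^2)/(1-u^2)-a^2\omega^2u^2+2a\omega su$. For $\zeta=0$ it is
real and at least $m^2u^2/C-C$. It equals $3r_0^2\omega_0^2u^2+o(m)$ for
$u=O(m^{-1/2})$. By the harmonic approximation for a nondegenerate well
\cite{Simon}, the two lowest eigenvalues are $\sqrt3r_0\omega_0+o(m)$ and
$3\sqrt3r_0\omega_0+o(m)$. The terms containing $\zeta$ are $O(1+mu^2)$. Up to a
bounded term, they have relative form bound $O(1/m)$. The lowest eigenvalue
therefore stays simple, depends holomorphically on $\zeta$, and moves by $O(1)$
\cite{Kato}. Thus $\lambda=(m-a\omega)^2+\sqrt3r_0\omega_0+o(m)$, uniformly in
$\zeta$.

Insert this in (\ref{phi}) and use (\ref{orbit}). With $\rho_0=1/(r_0-1)$ and
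$k=\sqrt3\omega_0$ we find $q=V+q_1$, where now
\begin{equation}
V=\omega_0^2\Big(1-\frac y{\rho_0}\Big)^2\frac{4+(4-r_0)y}{1+y},\qquad
|q_1|\lesssim m(1+\rho)^2,\qquad
q_1(x_0)=k\Big(\frac\zeta{\gamma_0}-1\Big)+o(m).
\end{equation}
Near its minimum $V=k^2(z-x_0)^2+O(m^2|z-x_0|^3)$. In the variable
$\xi=\sqrt k(z-x_0)$, Eq. (\ref{phi}) therefore converges locally uniformly to
\begin{equation}\label{weber}
\phi_{\xi\xi}+[\xi^2-i(2\nu+1)]\phi=0,\qquad \zeta/\gamma_0=1-i(2\nu+1).
\end{equation}

Let $\phi_-$ and $\phi_+$ be the ingoing and outgoing solutions of (\ref{phi}).
They can be chosen holomorphic in $\zeta$ \cite{Olver}. We must identify their
limits. Estimate (\ref{robin}) holds for $\phi_-$ with a fixed $\rho_L<\rho_0$.
The present $V$ is convex in $y$ and obeys (\ref{shape}) with $W=m\rho$. Also
$\alpha\to0$, and $x_1=x_0+3$ for large $m$. So the derivation of (\ref{main})
applies to $\phi_-$ on $[x_L,x_0]$ and to $\phi_+$ on $[x_0,\infty)$, with a new
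boundary term at $x_0$. On these intervals it gives
\begin{equation}
m^2\int\sigma^2\rho^2|\phi_\pm|^2dx\lesssim m\int\rho^2|\phi_\pm|^2dx
+\big(|\phi_\pm|^2+|\phi_\pm\phi_\pm'|\big)\Big|_{x_0}.
\end{equation}

Normalize $|\phi_\pm|^2+|\partial_\xi\phi_\pm|^2=1$ at $\xi=0$. For a large
constant $C$, the part of the integral on the right with $m\sigma^2\geq C$ is
absorbed by the left side. On the remaining part $\xi$ is bounded, and so is
$\phi_\pm$. It follows that $\int|\phi_\pm|^2|d\xi|\lesssim1$.

Take any sequence $m\to\infty$ along which $\zeta$ and the normalized data
converge. The limit of $\phi_\pm$ is a nonzero solution of (\ref{weber}). By
Fatou's lemma it is square integrable on the half line
$\pm[1+i\theta h(x_0)]\mathbb R_+$. It is therefore a multiple of the parabolic
cylinder function $D_\nu(\pm\sqrt2e^{-i\pi/4}\xi)$. Hence, uniformly on the disc,
\begin{equation}
\partial_\xi\ln\frac{\phi_+}{\phi_-}\Big|_{\xi=0}\ \longrightarrow\
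-4e^{-i\pi/4}\,\frac{\Gamma(\frac12-\frac\nu2)}{\Gamma(-\frac\nu2)} .
\end{equation}
The limit has a simple zero at $\nu=0$. By Hurwitz's theorem the left side
vanishes at some $\zeta=(1-i)\gamma_0+o(1)$. This gives a mode of (\ref{psi}), and
the transformation in the opposite direction turns it into a QNM.

Finally, by (\ref{orbit}), the inequality $\gamma_0<\pi T$ is equivalent to
\begin{equation}
\frac{4\sqrt3}{\sqrt{4-r_0}}+2\sqrt3\,(r_0-1)<r_0(r_0+3).
\end{equation}
The left side is convex on $[1,3]$, so it is at most its chord
$4+(4\sqrt3-2)(r_0-1)$. The right side is at least $4+5(r_0-1)$. Since
$4\sqrt3<7$ and $r_0>1$, this completes the proof of (\ref{C}).

We close with the conclusions that follow for scalar, electromagnetic and
gravitational perturbations of subextremal Kerr black holes.

(1) The relaxation time of the full spectrum satisfies
\begin{equation}
\frac1{\pi T}<\tau\leq\frac1{cT}\qquad(0\leq a<M).
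\end{equation}
The scaling $\tau\sim1/T$, inferred in \cite{Hod08} from individual multipoles,
thus holds for all multipoles together.

(2) By (\ref{A}) and (\ref{B}), any sequence of modes with $M\omega_I\to0$ has
$a/M\to1$ and $M(\omega-m\Omega)/(1+|m|)\to0$. Closeness to $m\Omega$ is assumed in
the matched expansions, and is here shown to be necessary. In particular, the
damping rates of all counter-rotating modes exceed a fixed multiple of $1/M$, up
to extremality.

(3) The relaxation bound of \cite{Hod07} holds strictly at every spin. The ratio
$\gamma_0/\pi T$ equals $4/(3\sqrt3)$ at $a=0$ and tends to $1$ as $a\to M$.

(4) The proof of (\ref{A}) is by contradiction and gives no numerical value of
$c$. The best constant remains to be found. We also leave open Gruzinov's question
\cite{Gruz} of whether $1/\pi\tau T$ has upper limit $1$ as $T\to0$. Our
statements concern QNM frequencies. They do not bound excitation amplitudes or the
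power-law tails that follow the ringdown.

\end{document}
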